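# Rank two representations of étale fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety over $\bar{\mathbb F}_p$, and let $\ell\ne p$. We prove that all but finitely many Zariski dense representations $\pi_1(X)\to \mathrm{SL}_2(\bar{\mathbb Q}_\ell)$ come from finitely many fibrations of $X$ over curves. The remaining ones are rigid and extend to the Weil group. In particular, Simpson's factorisation theorem for non-rigid rank two local systems holds in characteristic $p$, with no liftability hypothesis. The proof compares two descriptions of one cohomology class on a moduli stack of crystals. Frobenius weights force the class to exist, and $p$-curvature confines it to a divisor.

**Contents.** Introduction. 1. Local systems and their companions. 2. Families of crystals. 3. Extension classes. 4. Structure of the space of representations. Bibliography.

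## Introduction

Let $X$ be a connected smooth projective variety over $k=\bar{\mathbb F}_p$, and let $\ell\neq p$ be a prime. In [Pri], Pridham used Frobenius weights to show that the unipotent extensions of a Weil representation of $\pi_1(X)$ are governed by quadratic equations, as they are for Kähler groups. This describes the formal neighbourhood of such a representation.

Over $\mathbb C$, non-abelian Hodge theory also gives global statements, in which a family of representations is explained by a morphism of varieties. The basic one is Simpson's theorem that a non-rigid Zariski dense representation in $\mathrm{SL}_2(\mathbb C)$ comes from a curve ([Si], [CS]). Its proofs use harmonic maps, and say nothing about varieties which do not lift to characteristic zero. We establish it in characteristic $p$.

A *fibration* will mean a morphism $f:X\to B$ onto a smooth projective curve, with $f_*\mathcal O_X=\mathcal O_B$. A representation in $\mathrm{SL}_2$ *factors through* $f$ if the fundamental group of the geometric generic fibre acts through $\pm1$.

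**Theorem.** *Consider the conjugacy classes of continuous representations*
$$\rho:\pi_1(X)\to \mathrm{SL}_2(\bar{\mathbb Q}_\ell)$$
*with Zariski dense image. There are finitely many fibrations of $X$ such that all but finitely many $\rho$ factor through one of them. Every $\rho$ which factors through no fibration is rigid, and extends to the Weil group of a model of $X$ over a finite field.*

Here rigid means isolated in the deformation space. There is no restriction on $p$ or on $\ell\neq p$. It follows that all but finitely many of those $\rho$ which extend to a Weil group are of geometric origin. We also obtain restrictions on $\pi_1(X)$ which its pro-unipotent radical does not detect.

In Section 1, we reduce to surfaces and replace Weil representations by their crystalline companions. In Section 2, we construct a formal moduli stack of crystals which does not require a lift of $X$. We show that a component containing infinitely many companions must also contain a crystal $\mathcal W$ whose $p$-curvature is not nilpotent. This crystal plays the part of an unbounded representation in the complex theory.

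In Section 3, we study $\mathrm H^1(X,\mathcal W\otimes S^3\mathcal V)$, where $\mathcal V$ is one of the companions. The quadratic presentation supplies a class which survives on every curve of positive self-intersection. On the other hand, the $p$-curvature kills this class away from a divisor along which the family of companions is constant. In Section 4, we deduce that this divisor contains a fibre of a fibration, and then pass from Weil representations to arbitrary ones.

The closest earlier results are the complex theorems of [Si], [GS] and [CS], together with the finiteness theorem for fibrations in [Dz]. In characteristic $p$, Esnault and Kerz described special loci in rank one [EK2], and formulated a density conjecture [EK3] modelled on [Dr]. We prove the case of that conjecture which we need. Studying $\ell$-adic local systems through $p$-adic moduli goes back to Deligne, and such moduli are constructed for liftable varieties in [OS] and [AY]. Section 3.1 adapts the argument of [Pri]. Section 3.2 is suggested by [GL], with $p$-curvature replacing a holomorphic one-form as in [OV].

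Corlette and Simpson also treat open varieties, and show that the integral rigid representations not coming from curves come from Shimura varieties. We prove neither statement here. The analogue of the second is the subject of [KP].

## 1. Local systems and their companions

Write $F:X\to X$ for the geometric Frobenius of a model of $X$ over $\mathbb F_q$. We enlarge $q$ whenever convenient. Symmetric powers are denoted by $S^n$. Recall that $\pi_1(X)$ is topologically finitely generated.

### 1.1 Fibrations

**Definition 1.1.** A $\bar{\mathbb Q}_\ell$-local system $V$ of rank two is *full* if its monodromy is Zariski dense in $\mathrm{SL}_2$. It is *arithmetic* if $F^{n*}V\cong V$ for some $n>0$, or equivalently if it extends to a Weil group.

For a fibration $f$, let $\Delta_f\subset\pi_1(X)$ be the image of the fundamental group of the geometric generic fibre. This subgroup is normal. On a full local system it therefore acts either through $\pm1$ or with Zariski dense image.

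**Lemma 1.2.** *Suppose that a full local system $V$ factors through $f:X\to B$. Then there is a finite étale Galois cover $X'\to X$, with Stein factorisation $X'\to B'\to B$, such that $V|_{X'}$ is pulled back from $B'$. The curve $B'$ has genus at least $2$. An irreducible curve in $X$ is contracted by $f$ if and only if $V$ has finite monodromy on its normalisation. In particular, $V$ determines $f$.*

*Proof.* Choose $X'$ so that the monodromy group of $V|_{X'}$ is torsion-free. On the generic fibre, $V$ then comes from a representation of the Galois group of $k(B')$. Restricting to a curve in $X'$ which dominates $B'$ shows that inertia groups act through finite groups, hence trivially. Thus $V|_{X'}$ comes from $B'$, and $\pi_1(B')$ is non-abelian. Finally, the fundamental group of a normal curve dominating $B'$ has open image in $\pi_1(B')$. ∎

**Lemma 1.3.** *Let $\dim X\geq3$, and let $Y\subset X$ be a smooth complete intersection surface, so that $\pi_1(Y)=\pi_1(X)$. If $V$ is full and $V|_Y$ factors through a fibration $g$, then $V$ factors through a fibration of $X$ which depends only on $g$.*

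*Proof.* Let $h$ be a morphism from $X$ to a projective variety, with $\dim h(Y)\le1$. Then $\dim h(X)\le 1$, since otherwise $(h^*\theta)^2\cdot Y>0$ for $\theta$ ample. The same holds on finite étale covers.

Take $Y'\to B'$ as in Lemma 1.2, and let $X'$ be the corresponding cover of $X$. The map $\mathrm{Alb}(Y')\to\mathrm{Alb}(X')$ is an isogeny. So a multiple of $Y'\to \mathrm{Jac}(B')$ extends to $X'$, and the image of the extension is a curve. Let $X'\to B''$ be its Stein factorisation.

The map $Y'\to B''$ factors through $B'$. Inside $\mathrm H^1(Y',\mathbb Q_\ell)=\mathrm H^1(X',\mathbb Q_\ell)$ we have $\mathrm H^1(B')\subset \mathrm H^1(B'')$, so $g(B'')\geq g(B')\geq2$. By Hurwitz's formula, $B'\to B''$ is purely inseparable. Hence $V|_{X'}$ comes from $B''$.

By uniqueness in Lemma 1.2, the deck group preserves $X'\to B''$. The quotient is a fibration $f$ of $X$, and $\Delta_f$ acts on $V$ through a finite group, hence through $\pm1$.

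If $f_1,f_2$ arise in this way from the same $g$, then both contract the fibres of $g$. The first paragraph, applied to $(f_1,f_2)$, shows that they agree. ∎

The following is a familiar use of the Hodge index theorem (compare [To]).

**Lemma 1.4.** *Let $X$ be a surface, and $N\subset X$ a connected curve containing the support of an effective divisor $E\neq0$ with $E^2\geq0$. If $\pi_1(N)\to\pi_1(X)$ is not surjective, then $E^2=0$ and $N$ contains a fibre of a fibration.*

*Proof.* In some connected finite étale cover, the preimage of $N$ is disconnected. The pullback of $E$ is then a sum of at least two disjoint non-zero effective divisors $E_i$, with $E_i^2$ a positive multiple of $E^2$. By the Hodge index theorem, $E^2=0$ and the $E_i$ are numerically proportional.

Numerically trivial line bundles over $\bar{\mathbb F}_p$ are torsion. So suitable multiples of the $E_i$ are linearly equivalent, and hence free of base points. Taking norms shows that $E$ is semi-ample. Its associated morphism is the required fibration. ∎

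### 1.2 Crystalline companions

Put $W=W(k)$ and $K=W[1/p]$. An arithmetic full local system $V$ extends, over some finite field, to a lisse sheaf with trivial determinant. This sheaf is pure of weight $0$ [Laf]. By Kedlaya's theorem [Ke2], it has a *crystalline companion*: an $F$-isocrystal with the same characteristic polynomials of Frobenius at all closed points. We fix a companion for each $V$, and write $\mathcal V$ for the underlying convergent isocrystal on $X$, with coefficients in $\bar K$.

Let $Y$ be a connected smooth projective variety mapping to $X$. We use the following consequences of the theory of weights ([De], [Ke1], [DA]).

* The restrictions of $V$ and $\mathcal V$ to $Y$ are semisimple. The monodromy groups of direct sums of such restrictions have semisimple identity components.
* For a tensor construction $T$, the groups $\mathrm H^i(Y,T(V,V'))$ and $\mathrm H^i(Y,T(\mathcal V,\mathcal V'))$ are pure of weight $i$. By the trace formula, they have the same dimension.

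In particular, $V|_Y\cong V'|_Y$ if and only if $\mathcal V|_Y\cong\mathcal V'|_Y$. The monodromy groups of $V|_Y$ and $\mathcal V|_Y$ are either both finite or both $\mathrm{SL}_2$.

**Lemma 1.5.** *Let $\Sigma$ be a set of arithmetic full local systems which are pairwise non-isomorphic on $Y$. Let $\Phi$ be a coherent module with integrable connection on the generic fibre of a smooth formal lift of a dense affine open $Y^\circ\subset Y$. Then $S^3\mathcal V|_{Y^\circ}$ shares a constituent with $\Phi$ for only finitely many $V\in\Sigma$.*

*Proof.* Since $\Phi$ has finite length, it suffices to fix $V$ and show that $S^3\mathcal V$ and $S^3\mathcal V'$ share a constituent on $Y^\circ$ for only finitely many $V'$.

Let $G\subset\mathrm{SL}_2\times\mathrm{SL}_2$ be the monodromy group of $\mathcal V\oplus\mathcal V'$ on $Y$. Let $H\subset G$ be its monodromy group as a convergent isocrystal on $Y^\circ$. The main result of [AD, §2] says that $H$ contains a maximal torus of $G$. Moreover, $H$ is epimorphic in $G$, by Kedlaya's full faithfulness theorem (see [AD, §2.1]). There are three cases.

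If $G^\circ$ contains one of the two factors, then $H$ contains $(-1,1)$ or $(1,-1)$. This element acts by opposite signs on the two cubes, so they share no constituent.

If $G^\circ$ is the graph of an automorphism, then $S^2\mathcal V\cong S^2\mathcal V'$ on $Y$. So $V'|_Y$ is one of the finitely many quadratic twists of $V|_Y$.

Otherwise $G$ is finite and $H=G$, so a common constituent gives $\mathrm{Hom}_Y(S^3V,S^3V')\ne0$. The kernel of the monodromy of $V|_Y$ then acts on $V'$ through a finite subgroup of $\mathrm{SL}_2$ fixing a non-zero binary cubic. Such a group has order at most $3$. Thus $V'|_Y$ has monodromy of bounded order, which leaves finitely many possibilities. ∎

## 2. Families of crystals

In Sections 2 and 3, $X$ is a surface. We write $\mathcal O$ for the integers in a finite extension of $K$, enlarged when necessary, and $\varpi$ for a uniformiser.

### 2.1 Crystals without nilpotence

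Let $\mathfrak U$ be a smooth formal $W$-scheme lifting an affine open of $X$. Let $\mathcal D$ be Berthelot's ring of differential operators of level $1$ on $\mathfrak U$. For a coordinate vector field $\partial$, it contains the operators $\lfloor j/p\rfloor!\,\partial^j/j!$.

Two morphisms of lifts which agree modulo $p$ induce canonically isomorphic pullback functors on $\mathcal D$-modules [Be, §2.1]. Indeed, the Taylor series converges because $p^j/\lfloor j/p\rfloor!\to0$. No nilpotence condition is needed. We use level $1$ so that this also holds for $p=2$.

**Definition 2.1.** Let $R$ be a $W$-algebra which is either killed by a power of $p$, or noetherian and $p$-adically complete. A *crystal over $R$* is a system of finitely presented modules on the $\mathfrak U\hat\otimes R$, with $R$-linear actions of $\mathcal D$, compatible with these pullbacks. It is *flat* if it is flat over $R$.

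Crystals over $k$-algebras are equivalent, by Frobenius descent [Be, Thm. 2.3.6], to modules with integrable connection on the Frobenius twist $X^{(p)}$. Under this equivalence the operator
$$P_\partial=\frac{p!}{(p^2)!}\,\partial^{p^2}\in\mathcal D$$
acts, up to a unit, as the $p$-curvature. We write $\psi(\partial)$ for its action. On a tensor product it acts as $\psi(\partial)\otimes1+1\otimes\psi(\partial)$.

Convergent isocrystals form a full subcategory of crystals over $\mathcal O$ up to isogeny, closed under subquotients and extensions. Each has a lattice with torsion-free reduction: choose a stable lattice on one affine lift, and take all sections lying in its localisation at the generic point of $X$. Locally, each also has such a lattice on which $P_\partial\equiv0\bmod\varpi$, namely one which is stable under operators of level $2$.

The same definitions apply on curves.

**Lemma 2.2.** *For flat crystals $E,E'$ over a noetherian ring $R$, there is a perfect complex $\mathbf R(E,E')$ of $R$-modules, compatible with base change, such that*
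$$\mathrm H^i(\mathbf R(E,E')\otimes M)=\mathrm{Ext}^i(E,E'\otimes M)$$
*for finitely generated $R$-modules $M$.*

*Proof.* Suppose first that $p$ is nilpotent in $R$. Modulo $p$, the Spencer resolution shows that $E$ is locally a perfect complex of $\mathcal D\otimes R$-modules. This property lifts along nilpotent thickenings. Hence $\mathrm{RHom}(E,E')$ commutes with derived tensor products over $R$.

Its perfectness can be checked modulo $p$. There the Spencer resolution filters it by the perfect complexes $\mathrm{RHom}_{\mathcal O_{X^{(p)}}}(E,E'\otimes\Omega^j)[-j]$. For general $R$, take the limit over the rings $R/p^n$. ∎

**Proposition 2.3.** *Flat crystals over $W/p^n$-algebras form an algebraic stack $\mathcal M_n$, locally of finite type and with affine diagonal.*

*Proof.* We verify Artin's criteria in the form [Ha, Thm. A]. Descent, preservation of limits and homogeneity are checked on each lift, as for coherent sheaves. Automorphisms, deformations and obstructions are given by $\mathrm{Ext}^i(E,E\otimes M)$ for $i=0,1,2$ [Lo]. These are coherent functors by Lemma 2.2, which also shows that the diagonal is affine.

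It remains to prove effectivity over a complete noetherian local ring $R$. For $s\gg n$, the map
$$(a_0,\dots,a_{n-1})\mapsto\sum p^i\tilde a_i^{\,p^{s-i}}$$
sends $W_n(\mathcal O_X)$ to the centre of $\mathcal D/p^n$ on every lift, compatibly with gluing. The local Ext sheaves of any two crystals are therefore coherent sheaves on a proper $R$-scheme, namely a Frobenius twist of $W_n(X)\otimes R$. They commute with completion. By Grothendieck's comparison theorem, completion is bijective on Ext groups.

A formal crystal killed by $p$ is algebraic by Grothendieck's existence theorem, because $\mathcal D/p$ acts linearly over $p^2$-th powers. Every formal crystal is an iterated extension of such objects, so is algebraic. ∎

Fix a polarisation. Let $\mathcal N\subset\mathcal M_1$ be the open substack of Gieseker semistable connections on $X^{(p)}$ with the Hilbert polynomial of the trivial bundle of rank two. We use two results of Langer ([Lan1, Thm. 1.1], [Lan2, §5]).

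* $\mathcal N$ is a quotient stack by a general linear group, with a quasi-projective GIT quotient $M$.
* The morphism on $M$ given by the characteristic polynomial of the $p$-curvature is proper. In particular, the locus of nilpotent $p$-curvature is proper.

The corresponding open substacks of the $\mathcal M_n$ form a $p$-adic formal stack $\mathcal M$. Choose a smooth surjection $\mathrm{Spf}\,A\to\mathcal M$, with $A$ topologically of finite type over $W$. Let $\mathcal W$ denote the universal crystal.

**Lemma 2.4.** *The companion of every arithmetic full local system is a fibre of $\mathcal W$ at a point of $\mathrm{Spec}\,A[1/p]$.*

*Proof.* Take a lattice $E$ with torsion-free reduction. The class of this reduction in $K_0(X)$ is independent of the lattice, so it is fixed by some $F^{n*}$. Since $F^{n*}$ multiplies $\mathrm{ch}_i$ by $q^{ni}$, the Chern classes are numerically trivial. This gives the required Hilbert polynomial.

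If the reduction is unstable, replace $E$ by the kernel of the map to the destabilising quotient, and repeat. If this process did not stop, Langton's argument ([HL, 2.B.1], [Lan1, §5]) would give a lattice $E$ with compatible rank one quotient crystals of the $E/\varpi^n$, flat over $\mathcal O/\varpi^n$. Their limit would contradict the irreducibility of $\mathcal V$.

We thus obtain an $\mathcal O$-point of $\mathcal M$. It lifts to $\mathrm{Spf}\,A$ by smoothness. ∎

### 2.2 Leaving the nilpotent cone

The determinant of $\mathcal W$ is a crystal of rank one. By Lemma 2.2, the locus in $\mathrm{Spec}\,A[1/p]$ where it is trivial is closed.

**Definition 2.5.** A *family* $Z$ is an irreducible component of this locus. We write $A_Z$ for the corresponding integral quotient of $A$. Two families are *linked* if they are dominated by the same component of the analogous locus for $\mathrm{Spf}\,A\times_{\mathcal M}\mathrm{Spf}\,A$. We extend this to an equivalence relation.

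There are finitely many families. After extending scalars from $W$ to $\mathcal O$, we may assume that all the components just mentioned are geometrically irreducible. Generic ranks of maps between cohomology groups built from $\mathcal W$ are the same for linked families. Each equivalence class defines a reduced closed substack of $\mathcal M$, flat over $\mathcal O$, since the two projections are smooth.

Every $k$-point of $A_Z$ lifts to characteristic zero, where the determinant is trivial. Its $p$-curvature therefore has trace zero, so that $\psi(\partial)^2=-Q(\partial)$ for
$$Q=\det\psi.$$
We regard $Q$ as a quadratic form on a Frobenius twist of the tangent bundle, over the open set where the crystal is locally free.

**Proposition 2.6.** *If a family $Z$ contains the companions of infinitely many arithmetic full local systems, then some family linked to $Z$ has a $k$-point with $Q\neq0$.*

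*Proof.* Suppose not, and let $\mathcal Z\subset\mathcal M$ be the substack defined by the class of $Z$. Its special fibre $\mathcal Z_k$ lies over a proper subscheme of $M$.

Higher direct images of coherent sheaves along $\mathcal N\to M$ are coherent, by cohomological finite generation for reductive groups [TK]. So for an affine open $U\subset X$, every cohomology group of a coherent sheaf on $U\times\mathcal Z_k$ is a finite $\mathcal O(U)$-module.

Choose a lift $\mathfrak U=\mathrm{Spf}\,S$ of $U$ over $\mathcal O$, and a point $x\in\mathfrak U(\mathcal O)$. Let $\mathcal W_x$ be the restriction of $\mathcal W$ to $x\times\mathcal Z$, and put
$$H^i=\mathrm H^i\big(\mathfrak U\times\mathcal Z,\ \mathcal Hom(\mathrm{pr}_2^*\mathcal W_x,\mathcal W)\big).$$
The sheaf here has no $\varpi$-torsion. Thus $H^i$ is derived $\varpi$-complete, and $H^i/\varpi$ embeds in the cohomology of the reduction. It follows that $H^i$ is a finite $S$-module.

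Each $H^i$ also carries a connection along $\mathfrak U$, so $H^i[1/p]$ is projective. The sheaf $\mathcal W$ is locally free after inverting $p$. Cohomology and base change now identify the fibre of $H^0[1/p]$ at $x$ with $\mathrm{End}(\mathcal W_x)[1/p]$. In particular, this fibre contains the identity.

For any companion $\mathcal V$ in $Z$, evaluation gives a horizontal map
$$H^0[1/p]\otimes\mathcal V_x\to\mathcal V|_{\mathfrak U}.$$
It is surjective at $x$, hence surjective. All the $S^3\mathcal V|_{\mathfrak U}$ are therefore quotients of one module with connection. This contradicts Lemma 1.5, applied with $Y=X$. ∎

## 3. Extension classes

For a convergent isocrystal $\mathcal U$, we write $\mathrm H^1(X,\mathcal W\otimes\mathcal U)$ for $\mathrm{Ext}^1(\mathcal U^\vee,\mathcal W)[1/p]$. At a convergent fibre of $\mathcal W$, this is rigid cohomology. In families it is computed by Lemma 2.2, using a lattice in $\mathcal U^\vee$ with torsion-free reduction.

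A flat crystal with torsion-free fibres remains flat on any smooth curve $C\subset X$. So the restriction maps to $C$ also come from maps of perfect complexes.

### 3.1 Frobenius weights

**Proposition 3.1.** *Let $V$ be arithmetic, and full on a smooth connected curve $C\subset X$. Let $(R,\mathfrak m)$ be a complete noetherian local $\bar K$-algebra with residue field $\bar K$. Let $\mathcal W=(\mathcal W_n)$ be a deformation of $\mathcal V$ over the rings $R/\mathfrak m^n$, with trivial determinant. If*
$$\varprojlim\mathrm H^1(X,\mathcal W_n\otimes S^3\mathcal V)\longrightarrow\varprojlim\mathrm H^1(C,\mathcal W_n\otimes S^3\mathcal V)$$
*is zero, then $\mathcal W|_C$ is the trivial deformation.*

*Proof.* We first repeat the argument of [Pri, Thm. 2.10 and Cor. 2.11] for isocrystals. Fix a base point in $C$. Let $\Pi_X$ be the Tannaka group of the convergent isocrystals on $X$ whose constituents are among the $S^n\mathcal V$, and define $\Pi_C$ similarly. Both groups have reductive quotient $\mathrm{SL}_2$. A Levi decomposition of $\Pi_C$ gives compatible decompositions
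$$\Pi_C=\exp(\mathfrak u_C)\rtimes\mathrm{SL}_2,\qquad \Pi_X=\exp(\mathfrak u_X)\rtimes\mathrm{SL}_2 .$$

A power of Frobenius acts on both groups. After modifying it by conjugation with an element of $\Pi_C$, we may assume that it fixes the Levi subgroup pointwise. Since our category is closed under extensions, we have
$$\mathrm H^1(\mathfrak u_X)=\bigoplus_n\mathrm H^1(X,S^n\mathcal V)\otimes S^n,\qquad 
\mathrm H^2(\mathfrak u_X)\subset\bigoplus_n\mathrm H^2(X,S^n\mathcal V)\otimes S^n .$$
Here $S^n$ is the irreducible representation of $\mathrm{SL}_2$ of dimension $n+1$. These spaces have weights $1$ and $2$ respectively.

Frobenius is locally finite on the graded pieces of the dual of the lower central series, and hence on the continuous dual of $\mathfrak u_X$. Its weights therefore give an $\mathrm{SL}_2$-equivariant grading of $\mathfrak u_X$, with generators $\mathfrak u_{X,1}$ in degree $1$ and relations in degree $2$. The same applies to $C$, and $\mathfrak u_C\to\mathfrak u_X$ preserves degrees.

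After conjugation, the deformation is the standard representation on the Levi subgroup. It is then given by an equivariant Lie homomorphism
$$\alpha:\mathfrak u_X\to\mathfrak{sl}_2\otimes\mathfrak m .$$
The object $\mathcal W\otimes S^3\mathcal V$ corresponds to $L=S^1\otimes S^3\otimes R$, with $\mathfrak u_X$ acting through $\alpha$ on the factor $S^1$.

Choose an equivariant embedding $\iota:\mathfrak{sl}_2\to S^1\otimes S^3$. We have $\bigwedge^2\mathfrak{sl}_2\cong S^2$ and $S^1\otimes S^3\cong S^2\oplus S^4$. By Schur's lemma, there is a constant $c$ with
$$(\xi\otimes1)\iota(\eta)-(\eta\otimes1)\iota(\xi)=c\,\iota([\xi,\eta])\qquad(\xi,\eta\in\mathfrak{sl}_2).\tag{1}$$

Extend $\iota\alpha:\mathfrak u_{X,1}\to L$ to a derivation $y$ on the free pro-nilpotent Lie algebra on $\mathfrak u_{X,1}$. By (1), $y$ equals $c\,\iota\alpha$ in degree $2$. It therefore kills the relations, and descends to an equivariant derivation $y:\mathfrak u_X\to L$. Extending by zero on the Levi subgroup gives compatible classes in $\mathrm H^1(\Pi_X,L/\mathfrak m^nL)$.

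By hypothesis, these classes become coboundaries on $\Pi_C$. A coboundary which vanishes on the Levi subgroup comes from an $\mathrm{SL}_2$-invariant vector, and $S^1\otimes S^3$ has no non-zero invariants. Hence $y$ vanishes on $\mathfrak u_C$. It follows that $\alpha$ vanishes on $\mathfrak u_{C,1}$, and so on $\mathfrak u_C$. ∎

**Corollary 3.2.** *Let $Z$ be a family containing the companions of two non-isomorphic arithmetic full local systems $V,V'$. Let $C\subset X$ be a smooth connected curve with $C^2>0$. Then*
$$\mathrm H^1(X,\mathcal W\otimes S^3\mathcal V)\to\mathrm H^1(C,\mathcal W\otimes S^3\mathcal V)$$
*is non-zero at the generic point of every family linked to $Z$.*

*Proof.* It suffices to treat $Z$. By Lemma 1.4, $\pi_1(C)\to\pi_1(X)$ is surjective. So $V$ and $V'$ are full and non-isomorphic on $C$.

Let $R$ be the completed local ring of $A_Z\otimes\bar K$ at the point $\mathcal V$. It is flat over the domain $A_Z$. Over $R$, the crystal $\mathcal W$ gives a deformation of $\mathcal V$ by convergent isocrystals. Its determinant is trivial, because $\mathrm H^0(X,\det\mathcal W)$ has constant fibre dimension $1$ on the reduced scheme $Z$.

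Since $\mathrm H^0(C,\mathcal V\otimes S^3\mathcal V)=0$, the minimal complex computing cohomology on $C$ over $R$ starts in degree $1$. Its $\mathrm H^1$ is thus a submodule of a free $R$-module, and has no $A_Z$-torsion. If the restriction map vanished generically, it would therefore vanish over $R$.

By Proposition 3.1, $\mathcal W|_C$ would then be trivial over $R$. So $\mathrm{Hom}_C(\mathcal V,\mathcal W)$ would have positive generic rank on $Z$. Semicontinuity would give $\mathrm{Hom}_C(\mathcal V,\mathcal V')\ne0$, a contradiction. ∎

### 3.2 $p$-curvature

**Proposition 3.3.** *Let $\mathcal W$ be a flat crystal of rank two over $\mathcal O$. Suppose that its reduction is torsion-free, with $\mathrm{tr}\,\psi=0$ and $Q\neq0$. Let $\Gamma_1,\dots,\Gamma_r$ be the irreducible curves on which $Q$ vanishes. There are dense smooth affine opens $\Gamma_j^\circ\subset\Gamma_j$, and coherent modules with connection $\Phi_j$ on the generic fibres of lifts of them, with the following property.*

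*For every convergent isocrystal $\mathcal U$, every class in $\mathrm H^1(X,\mathcal W\otimes\mathcal U)$ vanishes on the complement of those $\Gamma_j$ for which*
$$\mathrm{Hom}(\mathcal U^\vee|_{\Gamma_j^\circ},\Phi_j)\neq0.$$

*Proof.* Represent the class by an extension $\mathcal Y$ of the trivial isocrystal by $\mathcal W\otimes\mathcal U$. Let $T$ be the union of the zero locus of $Q$ and the finite set where the reduction of $\mathcal W$ is not locally free.

*Away from $T$.* Near a point outside $T$, choose a coordinate field $\partial$ with $Q(\partial)$ invertible. Choose a lattice in $\mathcal U$ on which $P_\partial\equiv0$. On the tensor product lattice, $P_\partial$ reduces to the automorphism $\psi(\partial)\otimes1$.

Since $P_\partial$ is a scalar multiple of a power of $\partial$, the operator $\partial$ is bijective on $\mathcal W\otimes\mathcal U$. The de Rham complex is therefore acyclic, and $\mathcal Y$ has a unique local horizontal splitting. These splittings glue to a splitting $g$ over $X\setminus T$.

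*Polar parts.* Fix $\Gamma=\Gamma_j$. Choose an affine lift $\mathfrak U$ of a neighbourhood of its generic point, with étale coordinates $(z,w)$. We may arrange that $T$ meets this neighbourhood in $\Gamma^\circ=\{z=0\}$, that $\mathcal W$ is free, and that $Q(\partial_z)$ is a unit times $z^m$.

Put $S=\mathcal O(\mathfrak U)/(z)$, so that the $z$-adic completion of $\mathcal O(\mathfrak U)$ is $S[[z]]$. The module of polar parts is
$$\mathcal P=\mathcal O(\mathfrak U\setminus\Gamma)/\mathcal O(\mathfrak U)=z^{-1}S\langle z^{-1}\rangle .$$
Let $\mathcal P^\dagger\subset\mathcal P[1/p]$ consist of the series whose coefficients decay exponentially.

We claim that every $h\in\mathcal W\otimes\mathcal U\otimes\mathcal P[1/p]$ with $\partial_zh=0$ has coefficients in $\mathcal P^\dagger$. Shrinking $\Gamma^\circ$ does not change norms. To check the claim, we may therefore assume that $\mathcal U$ has a free lattice on which $P_{\partial_z}\equiv0$, and that $h$ is integral.

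In a basis, $P_{\partial_z}$ is a lift of $\psi(\partial_z)\otimes1$ plus $\varpi$ times an integral differential operator of order at most $p^2$. Multiply the equation $P_{\partial_z}h=0$ by that lift, and use $\psi^2=-Q$. This gives
$$z^mh=\varpi\,P'h,\tag{2}$$
where $P'$ is an integral operator raising pole orders by at most $p^2$. By induction, $h\bmod\varpi^n$ has a pole of order at most $n(m+p^2)$. The claim follows.

*The module $\Phi_j$.* Let $\Phi$ be the kernel of $\partial_z$ on $\mathcal W\otimes\mathcal P$. It is a complete saturated $S$-submodule. By (2) with $\mathcal U$ trivial, $\Phi/\varpi$ consists of polar parts of order at most $m$. Hence $\Phi$ is finite over $S$. Put $\Phi_j=\Phi[1/p]$, with the connection given by $\partial_w$.

Because $\mathcal U$ is convergent, its Taylor series in $z$ identifies it with the pullback of $\mathcal U|_{\Gamma^\circ}$ on the tube $|z|<1$. The ring of analytic functions on this tube acts on $\mathcal P^\dagger$. By the claim, we obtain an isomorphism compatible with $\partial_w$:
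$$\ker\big(\partial_z\mid\mathcal W\otimes\mathcal U\otimes\mathcal P[1/p]\big)\cong\Phi_j\otimes\mathcal U|_{\Gamma^\circ}.$$

*Extending the splitting.* Subtract from $g$ any section of $\mathcal Y$ over $\mathfrak U$ which lifts $1$. The difference has regular derivatives, so its polar part is horizontal. It therefore defines an element of $\mathrm{Hom}(\mathcal U^\vee|_{\Gamma^\circ},\Phi_j)$. If this group is zero, then $g$ extends across $\Gamma^\circ$.

Finally, $g$ extends across any isolated missing points. Indeed, on the generic fibre of an affine lift $\mathcal Y$ is a summand of a free module, and functions on a smooth formal surface extend across points. ∎

## 4. Structure of the space of representations

### 4.1 Weil representations

We now allow $X$ to have any dimension.

**Theorem 4.1.** *In every infinite set $\Sigma$ of pairwise non-isomorphic arithmetic full local systems on $X$, infinitely many members factor through the same fibration.*

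*Proof.* For curves there is nothing to prove, so by Lemma 1.3 we may assume that $X$ is a surface. We may replace $\Sigma$ by any countably infinite subset. By Lemma 2.4, we may then assume that all the companions lie in one family $Z$.

By Proposition 2.6, a linked family $Z'$ has a $k$-point $\zeta$ with $Q\neq0$. Let $\Gamma_1,\dots,\Gamma_r$ be the curves on which this $Q$ vanishes. Shrink $\Sigma$ so that, for each $j$, its members are either all isomorphic or pairwise non-isomorphic on the normalisation of $\Gamma_j$. Let $N$ be the union of the curves of the first kind.

*Step 1: $N$ is non-empty, and its intersection matrix is not negative definite.*

Suppose otherwise. A negative definite curve on a surface over $\bar{\mathbb F}_p$ can be contracted, with projective image [Ar, Thm. 2.9]. A general hyperplane section of the image gives a smooth connected curve $C\subset X\setminus N$ with $C^2>0$.

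By Corollary 3.2, for each $V\in\Sigma$ there is a non-zero $a_V\in A_{Z'}$ such that
$$\mathrm H^1(X,\mathcal W\otimes S^3\mathcal V)\to\mathrm H^1(C,\mathcal W\otimes S^3\mathcal V)\tag{3}$$
is non-zero at every point where $a_V\ne0$.

There is a point of $Z'$, specialising to $\zeta$, at which no $a_V$ vanishes. To see this, take the quotient of the completed local ring of $A_{Z'}$ at $\zeta$ by a minimal prime. It contains $A_{Z'}$, and is finite over some $\mathcal O[[t_1,\dots,t_d]]$. Each $a_V$ divides a non-zero power series. By Baire's theorem, some point of $(\varpi\mathcal O)^d$ avoids the zeros of these countably many series, and any point above it will do.

Apply Proposition 3.3 to the crystal $\mathcal W$ at this point. By Lemma 1.5, there is a $V\in\Sigma$ with
$$\mathrm{Hom}(S^3\mathcal V|_{\Gamma_j^\circ},\Phi_j)=0\quad\text{for every }\Gamma_j\not\subset N.$$
Since $S^3\mathcal V$ is self-dual, every class in $\mathrm H^1(X,\mathcal W\otimes S^3\mathcal V)$ vanishes on $X\setminus N$. Thus (3) is zero, a contradiction.

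Replace $N$ by a connected component which is not negative definite. It supports a divisor $E\neq0$ with $E^2\ge0$. Passing to the positive or the negative part, we may assume that $E$ is effective.

*Step 2: there is an $m>0$ with $F^{m*}V|_N\cong V|_N$ for all $V\in\Sigma$.*

Let $U$ be the common pullback of the members of $\Sigma$ to the normalisation of $N$. Enlarge $q$ so that $F^*U\cong U$, and so that $F$ fixes every component of the normalisation and every point $b$ of it lying above a singular point.

Each $V|_N$ is determined by gluing isomorphisms among the fibres $U_b$, modulo the algebraic group $\mathrm{Aut}(U)$. Frobenius acts on the gluing data through one element $\phi\in\prod_b\mathrm{GL}(U_b)$, which normalises the image of $\mathrm{Aut}(U)$.

Let $G$ be the Zariski closure of $\phi^{\mathbb Z}$, and let $m=[G:G^\circ]$. The stabiliser in $G$ of an $\mathrm{Aut}(U)$-orbit is a constructible subgroup, hence closed. For the orbit defined by an arithmetic $V$, it contains a power of $\phi$. It therefore contains $G^\circ$, and so contains $\phi^m$.

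*Step 3: the fibration.*

By Deligne's finiteness theorem [EK1], each power of $F$ fixes only finitely many full local systems. Also, $\pi_1(X)$ has only finitely many quadratic characters. So for all but finitely many $V\in\Sigma$, the $F^m$-orbit of $V$ contains some $V'$ which is not a twist of $V$ by a character of order at most $2$. By Step 2, $V'|_N\cong V|_N$.

In particular, $\pi_1(N)\to\pi_1(X)$ is not surjective. By Lemma 1.4, $N$ contains a fibre of a fibration $f$. By specialisation to this fibre, $\Delta_f$ lies in the image of $\pi_1(N)$. Thus $V$ and $V'$ are isomorphic on $\Delta_f$.

If $\Delta_f$ had Zariski dense image, then $\chi=\mathrm{Hom}_{\Delta_f}(V,V')$ would be a character of $\pi_1(X)$ with $V'\cong V\otimes\chi$. Taking determinants would give $\chi^2=1$, which we have excluded. Hence $V$ factors through $f$. ∎

**Corollary 4.2.** *There are fibrations $f_1,\dots,f_s$ of $X$ such that all but finitely many arithmetic full local systems factor through one of them.*

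*Proof.* Otherwise, by uniqueness in Lemma 1.2, we could choose an infinite set $\Sigma$ in which no two members factor through the same fibration. ∎

### 4.2 Arbitrary representations

Fix a semisimple residual representation of $\pi_1(X)$, of rank two and trivial determinant, over a finite field of characteristic $\ell$. Let $R$ be its universal pseudodeformation ring with trivial determinant [Ch]. This is a complete noetherian local ring, topologically generated by traces. Its $\bar{\mathbb Q}_\ell$-points are the semisimple representations in $\mathrm{SL}_2$ with the given reduction. A representation is *rigid* if it is an isolated point of $\mathrm{Spec}\,R[1/\ell]$.

After enlarging $q$, Frobenius acts on $R$. We need the following case of the conjecture of [EK3]. The use of de Jong's theorem for such statements is due to Drinfeld [Dr].

**Proposition 4.3.** *Arithmetic points are Zariski dense in every irreducible $F$-stable closed subset of $\mathrm{Spec}\,R[1/\ell]$.*

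*Proof.* Let $(A,\mathfrak m)$ be the corresponding integral quotient of $R$. Put $g_n=F^{n!}$, and let $I_n$ be the ideal generated by all $g_na-a$. Since the rings $A/\mathfrak m^j$ are finite, we have $g_n\to1$ and $I_n\to0$ in the $\mathfrak m$-adic topology.

*The ring $A/(I_n,\ell)$ is finite.* Otherwise we would obtain a $g_n$-invariant pseudorepresentation with values in some $\mathbb F[[t]]$, for $\mathbb F$ finite, whose traces are not all constant. It comes from a semisimple representation over a finite extension of $\mathbb F((t))$. After enlarging $q$, each constituent extends to the arithmetic fundamental group [dJ, §3].

De Jong's theorem [dJ, Thm. 1.2] says that such a representation of rank at most two has finite geometric monodromy on a curve. Restricting to a complete intersection curve gives the same conclusion on $X$. The traces are then constant, a contradiction.

*The artinian ring $(A/I_n)[1/\ell]$ is reduced.* A tangent vector is a $g_n$-invariant continuous pseudocharacter $T+\epsilon T'$, where $T$ is the trace of an arithmetic semisimple representation $\rho$. Let $\mathcal A$ be the quotient of the group algebra by the kernel of this pseudocharacter. By the Cayley–Hamilton identity, $\mathcal A$ is finite-dimensional, with radical $\ker\rho$.

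Thus $T'$ is a matrix coefficient of a representation with arithmetic constituents. By [Pri, Lemma 1.15], it is a function on Pridham's group ${}^W\!\varpi_1(X)$. Being invariant under a power of Frobenius, it has weight $0$. By [Pri, Cor. 1.18] and its proof, it factors through the reductive quotient.

So $T'$ is a linear combination of the characters of the constituents of $\rho$. But $T+\epsilon T'$ takes integer values on the idempotents of $\mathcal A$, which forces $T'=0$.

*Density.* Let $f\in A$ vanish at every arithmetic point. By the two preceding statements, $f\in I_nA[1/\ell]$ for all $n$. We show that $f=0$.

Write $A$ as a finite extension of $\Lambda=\mathbb Z_\ell[[t_1,\dots,t_d]]$, generated as a module by $e$ elements. Then every $I_n$ has $r=d+e$ generators. The extension is generically étale. So some $\sum a_j\otimes b_j\in A\otimes_\Lambda A$ kills the ideal of the diagonal and has $\delta=\sum a_jb_j\ne0$.

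Put $\delta_n=\sum a_jg_n(b_j)$ and $J_n=(g_nt_i-t_i)_i$. The map $a\otimes b\mapsto a\,g_n(b)$ is well defined modulo $J_n$. Therefore
$$\delta_nI_n\subset J_n,\qquad\delta_n\to\delta .$$

The maximal ideal is the only prime containing both $\ell$ and $\mathfrak m^nI_n$. By prime avoidance for cosets, we can choose
$$y_i\in g_nt_i-t_i+\mathfrak m^nI_n$$
so that $\ell,y_1,\dots,y_d$ is a system of parameters. Put $Y_n=(y_1,\dots,y_d)\subset I_n$. Then $\delta_nI_n\subset Y_n+\mathfrak m^nI_n$. By the determinant trick, $I_n/Y_n$ is killed by some $\delta'_n\equiv\delta_n^r\bmod\mathfrak m^n$. Thus a power of $\ell$ multiplies $\delta_n'f$ into $Y_n$.

A complete local domain has an element $c\ne0$ such that
$$c\,\big((x_1,\dots,x_d):x_{d+1}\big)\subset(x_1,\dots,x_d)$$
for every system of parameters [BH, §8.1]. Taking $x_i=y_i$ and $x_{d+1}$ a power of $\ell$, we get $c\,\delta'_nf\in I_n$. Letting $n\to\infty$ gives $c\,\delta^rf=0$, so $f=0$. ∎

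**Theorem 4.4.** *All but finitely many full local systems on $X$ factor through one of the fibrations $f_1,\dots,f_s$ of Corollary 4.2. The exceptions are arithmetic and rigid.*

*Proof.* Fullness is an open condition on $\mathrm{Spec}\,R[1/\ell]$, since it is equivalent to the irreducibility of $S^6$. A full $\rho$ factors through $f_i$ if and only if
$$(\mathrm{tr}\,\rho(\gamma))^2=4\quad\text{for all }\gamma\in\Delta_{f_i},$$
and this is a closed condition.

Let $\rho$ be full and not arithmetic. Let $Z$ be an irreducible component, containing $\rho$, of the Zariski closure of its Frobenius orbit. Then $Z$ has positive dimension, and is stable under a power of $F$.

By Proposition 4.3, arithmetic full points are dense in $Z$. By Corollary 4.2, all but finitely many of them satisfy one of the $s$ closed conditions above. So one of these conditions holds on all of $Z$, and $\rho$ factors through the corresponding $f_i$.

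The exceptions are therefore arithmetic, and finite in number. In each Jacobson scheme $\mathrm{Spec}\,R[1/\ell]$, they are the closed points of an open subset. Hence they are isolated. ∎

This proves the theorem of the introduction.

### 4.3 Consequences and examples

**Corollary 4.5.** *Every non-rigid Zariski dense representation $\pi_1(X)\to\mathrm{SL}_2(\bar{\mathbb Q}_\ell)$ factors through a fibration. On a finite étale cover of $X$, it is pulled back from a curve of genus at least $2$.*

*Proof.* Combine Theorem 4.4 with Lemma 1.2. ∎

**Corollary 4.6.** *All but finitely many arithmetic full local systems on $X$ are of geometric origin: over a dense open subset, they are subquotients of the cohomology of a family of varieties.*

*Proof.* With finitely many exceptions, $V|_{X'}$ is pulled back from a local system on a curve $B'$, as in Lemma 1.2. This local system is arithmetic, since $\pi_1(X')\to\pi_1(B')$ is surjective. It is thus of geometric origin, by the work of Drinfeld and Lafforgue [Laf]. Finally, $V$ is a summand of the direct image of $V|_{X'}$. ∎

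**Corollary 4.7.** *If $\pi_1(X)$ has infinitely many conjugacy classes of Zariski dense representations in $\mathrm{SL}_2(\bar{\mathbb Q}_\ell)$, then an open subgroup of $\pi_1(X)$ maps onto a non-abelian free pro-$\ell$ group.*

*Proof.* An open subgroup maps onto $\pi_1(B')$ for a curve $B'$ of genus at least $2$, and $\pi_1(B')$ has such a quotient. ∎

**Example 4.8.** Let $G$ be a profinite group whose open subgroups all have finite abelianisation. If $G$ maps onto $\mathrm{SL}_2(\mathbb Z_\ell[[t]])$, or onto
$$G_0=\prod_{n\geq1}\mathrm{SL}_2\big(W(\mathbb F_{\ell^n})\big),$$
then $G$ is not the fundamental group of a smooth projective variety over $\bar{\mathbb F}_p$. The first quotient gives infinitely many Zariski dense representations by specialising $t$, and the second by projecting to the factors.

For $\ell\geq5$, this applies to $G_0$ itself. Every continuous $\ell$-adic representation of $G_0$ factors through finitely many factors, and is semisimple. Its pro-algebraic completion therefore has trivial unipotent radical, so the quadratic presentation of [Pri] cannot exclude it.
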